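\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The fractal Weyl law for generic Schr\"odinger equations]{The fractal Weyl law for generic time-periodic Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study semiclassical Schr\"odinger equations on the line whose Hamiltonian is periodic in time, grows quadratically, and traps a hyperbolic Cantor set of dimension $2\nu$. The number of resonances in a fixed annulus is $O(h^{-\nu})$, and the fractal Weyl conjecture predicts that this exponent is attained. We prove that, for a residual set of smooth Hamiltonians independent of $h$, the upper growth exponent of the counting function is exactly $\nu$. We also obtain two consequences of the proof: a lower bound for every small $h$ after a small perturbation, and a generic bound on the spectral gap by half the classical escape rate.
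\end{abstract}

\maketitle

\section{Introduction}
We are concerned with the initial value problem
\begin{equation}\label{eq}
\begin{cases}
hD_tu+a^w(t,x,hD)u=0\\
u(s)=u_0
\end{cases}
\end{equation}
on the line, where $h$ is small and the real symbol $a(t,z)$, $z=(x,\xi)$, has bounded $z$-derivatives of order at least two. The propagator $S_a(t,s)$ moves wave packets along the Hamiltonian flow. The tails decay rapidly, by a theorem of Tataru \cite{Ta}, and Cordero, Nicola and Rodino \cite{CNR} showed that they decay exponentially when $a$ is analytic. These estimates control absolute values over a bounded time. They do not tell how much of the solution survives the interference which sets in later, when the flow is chaotic. For a periodic Hamiltonian, this is measured by the number of resonances.

Sj\"ostrand \cite{Sj90} discovered, for analytic autonomous Hamiltonians, that the number of long-lived resonances is bounded by a power of $h^{-1}$ given by the dimension of the trapped set. The bound was extended to smooth Hamiltonians in \cite{SZ} and to open quantum maps in \cite{NSZ}. The {\it fractal Weyl conjecture} asserts that its exponent is attained, at least generically; see \cite{LSZ} and the survey \cite{Zw17}. It is supported by numerical work, and it holds for the exactly solvable Walsh models of \cite{NZ07}. For differential operators, trace formulae have given roughly one resonance per unit frequency window \cite{GZ,JN,Sch}, which corresponds here to the exponent zero. We know of no smooth Hamiltonian with a fractal trapped set for which the conjectured exponent had been established.

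We shall establish it for generic members of the following class. Let $\chi$ be the time-one map of the Hamiltonian flow, and let the {\it trapped set} $K$ consist of the points whose full $\chi$-orbit is bounded. Our hypotheses are:
\begin{itemize}
\item[\bf (i)] $a\in C^\infty(\R\times\R^2)$ is real and has period $1$ in $t$;
\item[\bf (ii)] $a$ is the sum of a quadratic form in $z$, whose time-one map $A$ is hyperbolic, and of a function bounded with all its derivatives;
\item[\bf (iii)] $K$ is a horseshoe, that is, a hyperbolic set on which $\chi$ is conjugate to a transitive subshift of finite type with positive entropy.
\end{itemize}
An example is $a=\psi_1(t)\xi^2/2-\kappa\psi_2(t)(x^2/2+2e^{-x^2/2})$, where $\psi_1,\psi_2$ are periodic bumps of mean $1$ with disjoint supports. For large $\kappa$ its trapped set is a horseshoe on three symbols (cf.\ \cite{AA}).

Fix $a_0$ satisfying {\bf (i)} and {\bf (ii)}. Let $\mathcal E$ be the Fr\'echet space of real functions in $C^\infty(\R/\Z;\cS(\R^2))$, and let $\cU$ be the open set of those $a\in a_0+\mathcal E$ which satisfy {\bf (iii)}. For $a\in\cU$ put $U_a=S_a(1,0)$. As we show in Section 2, the resolvent $(\lambda-U_a)^{-1}:\cS(\R)\to\cS'(\R)$ continues meromorphically from $|\lambda|>1$ to $\C\setminus\{0\}$. Its poles are the {\it resonances}, and their multiplicities are the ranks of the residues. We set
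\[
\cN_a(h,r)=\#\{\text{resonances }\lambda:\ |\lambda|>r\}.
\]
For an ergodic measure $\mu$ on $K$, let $H(\mu)$ be its entropy and $\ell(\mu)$ its positive Lyapunov exponent. Then $\dim K=2\nu$, where $\nu=\max_\mu H(\mu)/\ell(\mu)$, and the maximum is attained at a unique measure $\mu_*$ \cite{MM,Pe}. The upper bound reads $\cN_a(h,r)\le C_rh^{-\nu}$. Our main result is the matching lower bound.

\begin{theorem}\label{main}
There is a residual, hence dense, subset $\mathcal R$ of $\cU$ such that every $a\in\mathcal R$ satisfies
\begin{equation}\label{law}
\limsup_{h\to0}\frac{\log \cN_a(h,r)}{\log(1/h)}=\nu\qquad\text{for}\quad 0<r<e^{-(1-\nu)\ell(\mu_*)/2}.
\end{equation}
More generally, for $a\in\mathcal R$ and every ergodic $\mu$ on $K$ with $H(\mu)>0$,
\begin{equation}\label{lawmu}
\limsup_{h\to0}\frac{\log \cN_a(h,r)}{\log(1/h)}\ge\frac{H(\mu)}{\ell(\mu)}\qquad\text{for}\quad 0<r<e^{(H(\mu)-\ell(\mu))/2}.
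\end{equation}
\end{theorem}

Neither the Hamiltonian nor the annulus depends on $h$. The theorem does not give the strongest form of the conjecture: we obtain an upper limit, and genericity refers to smooth symbols rather than to potentials or analytic symbols. Autonomous systems in two dimensions are not treated.

Two further results follow.\par\smallskip
{\bf (a)} {\it A bound for every small $h$.} For any $a\in\cU$ and all small $h$, the lower bound holds after a perturbation which depends on $h$ and is as small as we please in $\mathcal E$ (Theorem \ref{dense}).\par\smallskip
{\bf (b)} {\it The spectral gap.} Let $\gamma_{\rm cl}=\min_\mu(\ell(\mu)-H(\mu))$ be the classical escape rate. Generically, the gap is at most $\gamma_{\rm cl}/2$ (Corollary \ref{gap}). This is the analogue of one half of the conjecture of Jakobson and Naud \cite{JN}. In related settings the exponent is known to drop below $\nu$ at decay rates smaller than $\gamma_{\rm cl}/2$ \cite{Dy,Na,Va}, so a restriction on $r$ in \eqref{law} is to be expected.\par\medskip

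The proof has two parts. We first show that, after a small perturbation, $U_a^L$ has almost $h^{-\nu}$ singular values of the classically predicted size, where $L$ is an arbitrarily large multiple of $\log(1/h)$. For this we select trajectories which cross certain small regions exactly once, and place independent random quadratic Hamiltonians there. Averaging removes all quadruples of trajectories except those which are paired over every Ehrenfest time. In the second part, a perturbation of size $h^M$ converts these singular values into resonances. Since $L/\log(1/h)$ is arbitrarily large, so is $M$, and the perturbation is small in $C^\infty$.

Several ingredients have earlier sources. The pairing is a rigorous form of the diagonal approximation \cite{Be}. The iterated WKB construction follows \cite{AN,NZ09}, and the selection of trajectories is a symbolic form of Katok's approximation by horseshoes \cite{KH}. Regularization by small noise comes from \cite{HS,Sn} and was applied to resonances in \cite{Sj14}. Subharmonicity in a coupling constant was used for generic lower bounds in \cite{CH}.

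Section 2 defines the resonances and proves the upper bound. Section 3 passes from singular values to resonances. Sections 4 and 5 give the estimate on singular values, and Section 6 contains the proofs of Theorem \ref{main} and of {\bf (a)}, {\bf (b)}.\par\medskip

{\bf Notation.} We take $0<h\le1/2$ and write $\Op(b)=b^w(x,hD)$. The normalized Gaussian wave packet of width $\sqrt h$ centred at $z$ is $g_z$. The transform $Vf(z)=(2\pi h)^{-1/2}\langle f,g_z\rangle$ is an isometry into $L^2(\R^2)$. We denote by $\Pi$ the orthogonal projector onto the first $N=\lceil h^{-2}\rceil$ eigenfunctions of $x^2+h^2D^2$, by $\av$ the mean over the unit circle, and by $\|\cdot\|_2,\|\cdot\|_4$ the Schatten norms.

On $K$ we fix a H\"older continuous symplectic frame $(e^u,e^s)$ along the unstable and stable directions, such that $d\chi\,e^u=\pm J\,e^u\circ\chi$ with $J>1$. Thus $\ell(\mu)=\int\log J\,d\mu\ge H(\mu)$. For standard facts on hyperbolic sets we refer to \cite{KH}.

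\section{Resonances and weighted modulation spaces}
The derivatives of order at least two of $h^{-1}a(t,\sqrt h z)$ are bounded uniformly in $h$. The wave packet estimate of \cite{Ta}, whose analytic version is \cite[Theorem 5.2]{CNR}, therefore gives for every $M$
\begin{equation}\label{sparse}
|\langle S_a(t,s)g_z,g_w\rangle|\le C_M\big(1+h^{-1/2}|w-\chi_{t,s}(z)|\big)^{-M},\qquad 0\le s,t\le1,
\end{equation}
where $\chi_{t,s}$ is the flow. If $b$ is bounded with all its derivatives, $\Op(b)$ satisfies the same bound with the identity in place of $\chi_{t,s}$.

Let $a\in\cU$ and $d(z)=\operatorname{dist}(z,K)$.

\begin{lemma}\label{escape}
There is $p_0$ such that $\max_{|j|\le p_0}d(\chi^jz)\ge2d(z)$ for all $z$. Moreover, there is a Lipschitz function $E$ with $|E|\le Cd$ and $E\circ\chi-E\ge d$.
\end{lemma}
\begin{proof}
Since $\chi-A$ is bounded and $A$ is hyperbolic, $K$ is compact and the inequality holds for large $|z|$. Suppose next that $d(z)>0$ is small and $d(\chi^jz)<2d(z)$ for $|j|\le p_0$. The nearest points of $K$ form a pseudo-orbit. By shadowing, some $y\in K$ satisfies $|\chi^jz-\chi^jy|\le Cd(z)$ for $|j|\le p_0$, with $C$ independent of $p_0$. Hence $|z-y|\le Ce^{-cp_0}d(z)$, which is absurd for large $p_0$. The remaining points outside $K$ lie in a compact set disjoint from $K$ and have unbounded orbits, so it suffices to increase $p_0$.

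By iteration, $\max_{|j|\le n}d\circ\chi^j\ge(2n+2)d$ for some $n$. The function $E=\sum_{j=1}^n\sum_{i=0}^{j-1}(d\circ\chi^i-d\circ\chi^{-i-1})$ then satisfies $E\circ\chi-E=\sum_{|j|\le n}(d\circ\chi^j-d)\ge d$.
\end{proof}

In particular, any chain with $|z_{j+1}-\chi z_j|\le\delta$ obeys
\begin{equation}\label{chain}
d(z_j)\le\tfrac12\max_{|i|\le p_0}d(z_{j+i})+C\delta .
\end{equation}
Thus the bounded orbits of a nearby Hamiltonian stay near $K$. By structural stability $\cU$ is open, and each ergodic measure has a continuation with the same entropy and a continuously varying exponent.

\begin{proposition}\label{upper}
The resolvent of $U_a$ continues meromorphically to $\C\setminus\{0\}$, and $\cN_a(h,r)\le C_rh^{-\nu}$. For fixed $h$ and $r$, the function $a\mapsto\cN_a(h,r)$ is lower semicontinuous on $\cU$.
\end{proposition}
\begin{proof}
We use an escape function, as in \cite{Sj90,SZ}. For large $s$ and $R$ let $G=\operatorname{arcsinh}(E/(R\sqrt h))$, and let $\cH$ be the modulation space with norm $\|e^{-sG}Vf\|_{L^2}$. We have
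\[
|G(w)-G(w')|\le2\log\big(1+C|w-w'|/(R\sqrt h)\big),
\]
so $\cS\subset\cH\subset\cS'$ and $\cS$ is dense in $\cH$. By Lemma \ref{escape}, $G\circ\chi-G$ is nonnegative, and it is at least a fixed $c>0$ where $d\ge R\sqrt h$.

By \eqref{sparse}, the kernel of $\mathcal K=e^{-sG}VU_aV^*e^{sG}$ is bounded by
\[
h^{-1}k_R\big(h^{-1/2}(w-\chi z)\big)\,e^{-s(G(\chi z)-G(z))},\qquad k_R(\zeta)=k(\zeta)(1+C|\zeta|/R)^{2s},
\]
where $k$ is a fixed rapidly decreasing function. Choose $s$, and then $R$, so that $e^{-cs}\|k_R\|_{L^1}\le r/2$. By Schur's test, $\|\mathcal K1_{d\ge R\sqrt h}\|\le r/2$.

The measure $\mu_*$ is the Gibbs state of $-\nu\log J$, so it gives mass at least $c\epsilon^{2\nu}$ to small discs of radius $\epsilon$ centred on $K$. Hence $\{d<R\sqrt h\}$ has area $O(h^{1-\nu})$, and $\|\mathcal K1_{d<R\sqrt h}\|_2^2\le Ch^{-\nu}$.

On $\cH$ we thus have $U_a=U'+U''$ with $\|U'\|\le r/2$ and $\|U''\|_2^2\le Ch^{-\nu}$. This gives the continuation to $|\lambda|>r/2$, where the resonances are the eigenvalues on $\cH$. Triangularizing, we find orthonormal vectors $e_j$ with $\langle U_ae_j,e_j\rangle_\cH=\lambda_j$. If $|\lambda_j|>r$ then $\|U''e_j\|\ge r/2$, and the upper bound follows.

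Finally, by \eqref{sparse} the norm of $S_a(0,t)\Op(b(t))S_a(t,0)$ on $\cH$ is bounded by a seminorm of $b\in\mathcal E$. The Dyson series shows that, for fixed $h$, $U_{a+b}\to U_a$ in norm on $\cH$ as $b\to0$. This implies the semicontinuity.
\end{proof}

The next lemma allows us to perturb $U_a$ directly.

\begin{lemma}\label{realize}
For every neighbourhood $\mathcal W$ of $0$ in $\mathcal E$ there is a continuous seminorm $|\cdot|_*$ on $\cS(\R^2)$, independent of $h$, with the following property. If $q_1,q_2,q_3$ are real and $|q_j|_*\le1$, then for each $h$ there is $b\in\mathcal W$ such that
\[
U_{a+b}=U_a\,e^{-i\Op(q_1)/h}e^{-i\Op(q_2)/h}e^{-i\Op(q_3)/h}.
\]
\end{lemma}
\begin{proof}
Let $q^t$ be the symbol of $S_a(t,0)\Op(q)S_a(0,t)$. Egorov's construction writes $q^t$ as $\sum_{j<n}h^jq^t_j$ plus $h^n$ times the symbol of
\[
\int_0^tS_a(t,s)\Op(r_s)S_a(s,t)\,ds .
\]
Here $q_j^t$ and $r_s$ depend continuously on $q$ in $\cS$, uniformly in $h$. By \eqref{sparse}, conjugation by the propagator is continuous on $\cS(\R^2)$, up to a power of $h$ which depends only on the seminorm being estimated. Taking $n$ large, we see that $q\mapsto q^t$ is continuous on $\cS$ uniformly in $h$. The Heisenberg equation gives the same for the $t$-derivatives.

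Now set $b=\sum_j\psi_j(t)(q_j)^t$, where $\psi_3,\psi_2,\psi_1$ have integral $1$ and successive disjoint supports in $(0,1)$. The identity follows in the interaction picture.
\end{proof}

\section{From singular values to resonances}

\begin{lemma}\label{noise}
Let $G(\zeta)=\sum_{j\ge1}G_j\zeta^j$ be holomorphic near the closed unit disc, with values in square matrices of size at most $N$, $N\ge2$. Let $0<\delta\le1/N$, and suppose that $G_L$ has $n$ singular values $\ge N^5/\delta$. Then there is a Hermitian matrix $Q$ with $\|Q\|\le2\delta$ such that
\[
\av\log\big|\det\big(1-(e^{iQ}-1)G\big)\big|\ge\frac{n}{12(L+1)}-4 .
\]
\end{lemma}
\begin{proof}
Put $F=1+2G$, $t_1=\delta/(2N^4)$ and $t=t_1/N$.

{\it Step 1.} Let $T_k$ be the lower triangular block Toeplitz matrix formed with the first $k$ Taylor coefficients of $F$, and let $\phi(k)=\log\det(1+t^2T_k^*T_k)$. The determinant of $1+X^*X$ is the sum of the squared moduli of all minors of $X$. For a block triangular $X$, these include the products of minors of the diagonal blocks. Hence $\phi$ is superadditive.

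Moreover, $T_k^*T_k$ is bounded above by the block Toeplitz matrix with symbol $F^*F$. By Szeg\H o's theorem \cite{BS}, the logarithm of the $k$-th Toeplitz determinant of a smooth positive definite symbol, divided by $k$, tends to the mean of its log-determinant. Since $2G_L$ is a block of $T_{L+1}$, we obtain
\[
\av\log\det(1+t^2F^*F)\ge\frac{\phi(L+1)}{L+1}\ge\frac{n\log2}{L+1}.
\]
Let $s_j(\zeta)$ be the singular values of $F(\zeta)$. From $\log(1+t^2s^2)\le2\log_+(t_1s)+N^{-2}$ it follows that
\[
X:=\av\sum_j\log_+(t_1s_j)\ge\frac{n\log2}{2(L+1)}-\frac12 .
\]

{\it Step 2.} Set $I(B)=\av\log|\det(1-iBF)|$. Let $\Gamma$ have independent standard complex Gaussian entries. In computing $\E\log|\det(1-it_1\Gamma F(\zeta))|$ we may assume, by unitary invariance, that $F(\zeta)=\operatorname{diag}(s_j)$. By subharmonicity in each entry, the expectation does not increase when the off-diagonal entries of $\Gamma$ are replaced by zero. Therefore
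\[
\E\,I(t_1\Gamma)\ge\av\sum_j\E\log_+(t_1s_j|\Gamma_{jj}|)\ge X/e .
\]
On the other hand $I(t_1\Gamma)\le X+N\|\Gamma\|$ and $\E\|\Gamma\|^2\le N^2$. The event $\|\Gamma\|>N^3$ thus contributes at most $N^{-4}X+1$. Consequently some $B$ with $\|B\|\le t_1N^3$ has $I(B)\ge X/4-1$. (If $X\le4$, take $B=0$.)

{\it Step 3.} Write $B=B_1+iB_2$ with $B_1,B_2$ Hermitian. Let $\omega$ be the harmonic measure of $\C\setminus[-N,N]$ at $i$. The Green function of this domain with pole at infinity equals $\operatorname{arcsinh}(1/N)$ at $i$. Hence every polynomial $p$ of degree at most $N$ satisfies $\log|p(i)|\le\int\log|p|\,d\omega+1$.

Apply this to $p(\tau)=\det(1-i(B_1+\tau B_2)F(\zeta))$ and average in $\zeta$. We find a real $\tau\in[-N,N]$ for which the Hermitian matrix $B'=B_1+\tau B_2$ satisfies $I(B')\ge X/4-2$ and $\|B'\|\le\delta$. With $Q=2\arctan B'$ we have
\[
1-(e^{iQ}-1)G=(1-iB')^{-1}(1-iB'F).
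\]
Since $|\det(1-iB')|\le e$, the lemma follows.
\end{proof}

\begin{proposition}\label{convert}
Let $a\in\cU$, $0<r<r'<1$ and $0<\delta\le1/N$. Suppose that $\Pi U_a^L\Pi$ has $n$ singular values $\ge (r')^LN^5/\delta$. Then there is a self-adjoint $Q=\Pi Q\Pi$ with $\|Q\|\le2\delta$ such that $U_ae^{iQ}$ has at least $cn/L-C$ resonances in $|\lambda|>r$. The constants $c,C>0$ depend only on $r'$.
\end{proposition}
\begin{proof}
Let $Z\subset\cH$ be the spectral subspace of $U_a$ for $|\lambda|>r$. If $\dim Z\ge n/4$, take $Q=0$. Otherwise let $\Pi'$ be the orthogonal projector onto $\operatorname{Ran}\Pi\ominus\Pi Z$. Since $\Pi'Z=0$, the matrix function
\[
G(\zeta)=\Pi'(\lambda-U_a)^{-1}U_a\Pi',\qquad \lambda=r'/\zeta,
\]
is holomorphic for $|\zeta|<r'/r$. Its coefficient $G_L=(r')^{-L}\Pi'U_a^L\Pi'$ has at least $n/2$ singular values $\ge N^5/\delta$.

Take $Q=\Pi'Q\Pi'$ from Lemma \ref{noise}, and let $f=\det(1-(e^{iQ}-1)G)$. This is the perturbation determinant of the pair $U_ae^{iQ},U_a$. By the Weinstein--Aronszajn formula \cite[IV.6]{Ka}, its order at a point is the difference of the two multiplicities. So a zero of $f$ gives a resonance of $U_ae^{iQ}$ of at least the same multiplicity.

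As $U_ae^{iQ}$ is unitary on $L^2$, its resonances satisfy $|\lambda|\le1$, and the zeros of $f$ satisfy $|\zeta|\ge r'$. Since $f(0)=1$, Jensen's formula gives at least $\av\log|f|/\log(1/r')$ zeros in the unit disc.
\end{proof}

\section{Propagation along long words}
In this section and the next we fix $a\in\cU$ and an ergodic measure $\mu$, with entropy $H>0$ and exponent $\ell$. We identify $K$ with the subshift.

\begin{lemma}\label{code}
For every $\eta>0$ there are arbitrarily large $m$, and sets $\cB$ of at least $e^{(H-\eta)m}$ words of length $m$, called letters, with these properties. Every concatenation of letters is admissible. In a concatenation, letters occur only at positions which are multiples of $m$. If the itinerary of $z$ begins with a letter, then $|\sum_{j<m}\log J(\chi^jz)-\ell m|\le\eta m$.
\end{lemma}
\begin{proof}
Choose a simple cycle $\pi$ in the transition graph whose last symbol has a successor $s$ different from its first symbol. Let $\epsilon\ll\eta$. Since $\mu$ has no atoms, the cylinder $[\pi^{t_0}]$ has measure less than $\epsilon/4$ for some $t_0$.

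For large $n$, the ergodic and Shannon--McMillan--Breiman theorems provide $e^{(H-\epsilon)n}$ words $\omega$ of length $n$ which contain $\pi^{t_0}$ at most $\epsilon n/2$ times, and on which the Birkhoff sum of $\log J$ is within $\epsilon n$ of $\ell n$. They do not contain $\pi^t$, where $t=\lceil\epsilon n\rceil$. A fixed proportion of them admit the same connecting words $\omega',\omega''$ of bounded length which make $\pi^{2t}s\,\omega'\omega\,\omega''$ a loop. These loops are our letters.

Consider an occurrence of $\pi^{2t}s$ in a concatenation. Its run $\pi^{2t}$ cannot lie inside $s\omega'\omega\omega''$, so it overlaps the initial run of a letter. The two runs are in phase, because the symbols of $\pi$ are distinct. Both end at a break of periodicity, so they coincide.
\end{proof}

We now introduce parameters, chosen in this order: large integers $p$ and $k_0$; a small $\eta>0$; a small $\varrho>0$; a large $m$ as in Lemma \ref{code}; some cutoffs; a small $\theta_0>0$. Then we let $h\to0$.

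We write $X\lessapprox Y$ if $X\le Ch^{-C_0\eta}Y$, where $C_0$ depends only on $a,\mu,p,k_0$, and $C$ is independent of $h$ and of the variables $w,\theta$ below. We write $X\approx Y$ if this holds in both directions. The exponents $C_0\eta$ can be made as small as we need.

\medskip
{\bf Words.} Let $k=4p+k_0$. Select in $\cB$ letters $c_0,\dots,c_k$ and sets $\cB_1,\dots,\cB_k$ of $\lfloor e^{(H-2\eta)m}\rfloor$ letters each, using no letter twice. Let $T=(B+2)m$ be the largest multiple of $m$ not exceeding $\log(1/h)/((2p+1)\ell)$. Put
\begin{equation}\label{sizes}
L=k_0T,\qquad \Lambda=e^{\ell T}\asymp h^{-1/(2p+1)},\qquad D=|\cB_i|^B\approx e^{HT}.
\end{equation}
A {\it long word} is a word
\[
w=c_0c_0\,w_1\,c_1c_1\,w_2\cdots w_k\,c_kc_k,\qquad w_i\in\cB_i^B .
\]
There are $D^k$ of them. For $p\le i\le k-p$, the $i$-th {\it window} of $w$ is $(w_{i-p+1},\dots,w_{i+p})$.

A {\it vertex} $v$ is an admissible word of length $2m$. Let $K_v$ be the set of points whose symbols at positions $-m,\dots,m-1$ form $v$, and write $v\to v'$ if $\chi(K_v)$ meets $K_{v'}$. A long word defines a path $v_0\to\dots\to v_{kT}$. By Lemma \ref{code}, this path visits the vertex $o_i=c_ic_i$ exactly once, at time $iT$.

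\medskip
{\bf The perturbation.} Choose $\varphi_v,\tilde\varphi_v\in C_c^\infty(\R^2;[0,1])$ with $\varphi_v=1$ near $K_v$ and $\tilde\varphi_v=1$ near $\supp\varphi_v$. We take the supports of the $\tilde\varphi_v$ disjoint, and such that $\chi(\supp\tilde\varphi_v)$ meets $\supp\tilde\varphi_{v'}$ only if $v\to v'$.

Let $\theta=(\theta_p,\dots,\theta_{k-p})$ be a family of real polynomials of degree at most two on $\R^2$, with $|\theta|\le\theta_0$. Define
\[
q_\theta=\sum_i\tilde\varphi_{o_i}\theta_i,\qquad U_\theta=U_ae^{-i\Op(q_\theta)/h},\qquad F_v=U_\theta\Op(\varphi_v).
\]
Let $\chi_\theta$ be the canonical transformation of $U_\theta$. Note that $\|F_v\|\le1+Ch$.

\medskip
{\bf Charts.} Pick $z_v\in K_v$, and use the affine symplectic coordinates centred at $z_v$ with axes $e^u,e^s$. They are quantized by metaplectic operators and phase space shifts. Our order of choices lets us assume that $\supp\tilde\varphi_v\subset[-\eta\varrho,\eta\varrho]^2$ and that $\log J$ varies by at most $\eta$ on $K_v$. We may also assume that, in the charts of any edge $v\to v'$,
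\begin{equation}\label{chart}
|\chi_\theta(0)|\le\eta\varrho,\qquad \big\|d\chi_\theta\mp\operatorname{diag}(J(z_v),J(z_v)^{-1})\big\|\le\eta\quad\text{on }[-\varrho,\varrho]^2 .
\end{equation}

Let $\xi=S_0'(x)$ be the local unstable manifold of $z_{o_0}$ for $\chi$, and $x=R'(\xi)$ the local stable manifold of $z_{o_k}$. Both have slope at most $1/2$. Take $\psi\in C_c^\infty(-\varrho,\varrho)$ equal to $1$ on $[-\varrho/2,\varrho/2]$. Let $f=\psi e^{iS_0/h}$ in the chart of $o_0$. Let $f'$ have semiclassical Fourier transform $\psi e^{-iR/h}$ in the chart of $o_k$. The amplitude of a long word is
\[
\mathcal A_w(\theta)=\langle F_{v_{kT-1}}\cdots F_{v_0}f,f'\rangle .
\]

\begin{proposition}\label{wkb}
Each long word determines an orbit of $\chi_\theta$ which joins these two curves and lies, at time $j$, where $\varphi_{v_j}=1$. Its position $z_{w,i}(\theta)$ at time $iT$ has uniformly bounded derivatives of every order. For every $M$,
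\[
\mathcal A_w=e^{iS_w/h}b_w+O(h^M),
\]
where $S_w(\theta)$ is smooth and real and, with $\mathfrak b=h^{1/2}\Lambda^{-k/2}$,
\begin{equation}\label{amp}
|b_w|\approx\mathfrak b,\qquad |\partial_\theta^\gamma b_w|\lessapprox\mathfrak b\quad\text{for all }\gamma .
\end{equation}
Finally, for $p\le i\le k-p$ there are smooth vector fields $Y_{i,P}$ in $\theta$, independent of $w$ and $h$, and linear in the polynomial $P$ of degree at most two, such that
\begin{equation}\label{action}
Y_{i,P}S_w=-P(z_{w,i}).
\end{equation}
\end{proposition}
\begin{proof}
{\it The orbit.} By \eqref{chart}, $\chi_\theta$ maps a graph $\xi=\sigma_j(x,\theta)$ over $[-\varrho,\varrho]$, with $|\sigma_j|\le\varrho$ and slope at most $1$, onto a curve containing another such graph $\sigma_{j+1}$. We start from $\sigma_0=S_0'$. Let $y_j(x',\theta)$ be the abscissa of the preimage of $(x',\sigma_{j+1}(x',\theta))$. Then $|\partial_{x'}y_j|=J(z_{v_j})^{-1}(1+O(\eta))$, which is uniformly less than $1$.

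Write $\chi_\theta=(X,\Xi)$, and apply $\partial_x^n\partial_\theta^\gamma$ to the identity $\sigma_{j+1}(X(x,\sigma_j),\theta)=\Xi(x,\sigma_j)$. This expresses $\partial_x^n\partial_\theta^\gamma\sigma_{j+1}$ as $\partial_x^n\partial_\theta^\gamma\sigma_j$ times
\[
(\Xi_\xi-X_\xi\,\partial_x\sigma_{j+1})(\partial_{x'}y_j)^n,
\]
plus terms with derivatives of lower total order, or of the same total order and lower order in $\theta$. The displayed factor is uniformly less than $1$ in modulus. By induction, all derivatives of $\sigma_j$ and $y_j$ are bounded uniformly in $j$. The same argument bounds the derivatives of the compositions $y_i\circ\dots\circ y_j$.

The last graph meets $x=R'(\xi)$ once, transversally. This defines the orbit and bounds its derivatives. For $\theta=0$ it is the orbit in $K$ which follows the past of $z_{o_0}$, then $w$, then the future of $z_{o_k}$. For other $\theta$ it moves by $O(\theta_0)$, so it stays where the cutoffs equal $1$.

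{\it The amplitude.} In the charts of an edge, $F_v$ has the standard local form of a Fourier integral operator \cite[Chapters 10, 11]{Zw12}. Modulo $O(h^\infty)$,
\[
F_vu(x')=(2\pi h)^{-1}\iint e^{i(\phi(x',\xi,\theta)-x\xi)/h}\alpha(x',\xi,\theta;h)u(x)\,dx\,d\xi .
\]
Here $\phi$ generates $\chi_\theta$, and $\alpha$ is a compactly supported classical symbol, smooth in $\theta$, whose principal part has modulus $|\phi_{x'\xi}|^{1/2}\varphi_v(\phi_\xi,\xi)$. If $\partial_xS_j=\sigma_j$, stationary phase gives
\[
F_{v_j}(e^{iS_j/h}b)=e^{iS_{j+1}/h}\sum_{l<M}h^l(\mathcal D_{j,l}b)\circ y_j+O_{L^2}(h^M\|b\|_{C^{2M+3}}),
\]
with $\partial_xS_{j+1}=\sigma_{j+1}$. The $\mathcal D_{j,l}$ are differential operators of order $2l$, with coefficients uniformly bounded in $C^\infty$. The operator $\mathcal D_{j,0}$ is multiplication by a function of modulus $\varphi_{v_j}|\partial_{x'}y_j|^{1/2}$.

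After $n$ steps, the coefficient $b_{n,l}$ of $h^l$ is a sum of at most $n^l$ compositions. In each of them, at most $l$ steps use an operator other than $\mathcal D_{j,0}$. When we differentiate by Leibniz' rule, all but a bounded number of the $n$ factors in each term remain undifferentiated. Hence
\[
|\partial^\gamma_{x,\theta}b_{n,l}|\le C_{\gamma,l}\,n^{C_{\gamma,l}}\prod_{j<n}(1+C\eta)J(z_{v_j})^{-1/2}.
\]
On the orbit, $|b_{n,0}|\ge\prod_{j<n}(1-C\eta)J(z_{v_j})^{-1/2}$. For $n=kT$ both products are $\approx\Lambda^{-k/2}$, by Lemma \ref{code}. The remainders add up to $h^M$ times a power of $\log(1/h)$, and $M$ is arbitrary. Pairing with $f'$ is one more nondegenerate stationary phase integral, and contributes a factor $\asymp h^{1/2}$. This proves \eqref{amp} for small $\eta$.

{\it The action.} Modulo $O(h^\infty)$, $F_v$ depends on $\theta_i$ only for $v=o_i$, and then it equals $U_ae^{-i\Op(\theta_i)/h}\Op(\varphi_v)$. Differentiating in a direction $\dot\theta$, we have
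\[
ih\,\partial_{\dot\theta}\,e^{-i\Op(\theta_i)/h}=e^{-i\Op(\theta_i)/h}\Op(P),\qquad P=\int_0^1\dot\theta\circ\kappa_s\,ds,
\]
where $\kappa_s$ is the affine Hamiltonian flow of $\theta_i$. For small $\theta_0$ the map $\dot\theta\mapsto P$ is invertible, and its inverse defines $Y_{i,P}$. Comparing principal symbols, $Y_{i,P}\phi$ equals $-P$ at the initial point of the step. Now $S_w$ is the critical value of the sum of all the phases, and $o_i$ is visited once. This gives \eqref{action}.
\end{proof}

\begin{lemma}\label{sep}
If $w$ and $w'$ have different $i$-th windows, then $\Delta=z_{w,i}-z_{w',i}$ satisfies $|\Delta|\gtrapprox\Lambda^{-p}$ and $|\partial_\theta^\gamma\Delta|\lessapprox|\Delta|$ for all $\gamma$.
\end{lemma}
\begin{proof}
Let $n\le pT$ be the least integer such that the two paths have different vertices at time $iT+n$ or $iT-n$. At that time the distance between the orbits is bounded below. While the vertices agree, the difference of the orbits stays bounded and is transported by matrices as in \eqref{chart}.

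In either direction of time it grows by at most $J(1+C\eta)$ per step. It grows by at least $J(1-C\eta)$ per step forwards if its $x$-component is the larger one, and backwards otherwise. Hence $|\Delta(\theta)|\approx e^{-\ell n}$ for all $\theta$. All derivatives of $\Delta$ are bounded, so interpolation gives $|\partial^\gamma\Delta|\le C_\gamma\sup|\Delta|^{1-\eta}\lessapprox e^{-\ell n}$.
\end{proof}

\section{Singular values of the propagator}
For $\tau=(\tau_v)$ with $\tau_v\in[0,2\pi]$, put
\[
U_{\theta,\tau}=U_\theta\exp\Big(i\Op\big(\textstyle\sum_v\tau_v\tilde\varphi_v\big)\Big).
\]

\begin{theorem}\label{sing}
Let $s<H/\ell$, $0<\rho<e^{(H-\ell)/2}$ and $M_0>0$. The parameters can be chosen, with $\theta_0$ arbitrarily small, so that the following holds for all small $h$. We have $L\ge M_0\log(1/h)$, and for some $\theta,\tau$ the operator $\Pi U_{\theta,\tau}^L\Pi$ has at least $h^{-s}$ singular values $\ge\rho^L$.
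\end{theorem}

\begin{proof}
Let $\alpha$ range over the first windows $(w_1,\dots,w_{2p})$ of long words, and $\beta$ over the last windows. Define the $D^{2p}\times D^{2p}$ matrix
\[
\cM_{\beta\alpha}(\theta)=\sum_{w=(\alpha,\dots,\beta)}\mathcal A_w(\theta).
\]
Let $\E$ denote the average against a fixed smooth probability density supported in $|\theta|<\theta_0$. We use the following estimates, whose proof comes afterwards.

\begin{proposition}\label{moments}
We have $\E\|\cM\|_2^2\gtrapprox\mathfrak b^2D^k$ and $\E\|\cM\|_4^4\lessapprox\mathfrak b^4D^{2k-2p+1}$.
\end{proposition}

Let $\sigma^2=\frac12D^{-2p}\,\E\|\cM\|_2^2$. The singular values below $\sigma$ account for at most half of $\E\|\cM\|_2^2$. By the Cauchy--Schwarz inequality, the expected number of the others is at least $(\E\|\cM\|_2^2)^2/(4\E\|\cM\|_4^4)$. We can therefore fix $\theta$ such that $\cM$ has $n$ singular values $\ge\sigma$, where
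\begin{equation}\label{count}
n\gtrapprox D^{2p-1},\qquad \sigma^2\gtrapprox h\Lambda^{-k}D^{k-2p}.
\end{equation}

We next express $\cM$ through the propagators. The vectors
\[
f_\alpha=\Op(\tilde\varphi_{o_{2p}})F_{v_{2pT-1}}\cdots F_{v_0}f,\qquad f'_\beta=F^*_{v_{(k-2p)T}}\cdots F^*_{v_{kT-1}}f'
\]
depend only on the first and the last window respectively. They are bounded in $L^2$. They are microlocalized in a fixed compact set, so $\Pi$ fixes them modulo $O(h^\infty)$. We claim that
\begin{equation}\label{expand}
\langle U_{\theta,\tau}^Lf_\alpha,f'_\beta\rangle=\Big\langle\Big(\sum_ve^{i\tau_v}F_v\Big)^Lf_\alpha,f'_\beta\Big\rangle+O(h^\infty).
\end{equation}

Indeed, $U_{\theta,\tau}\Op(\varphi_v)=e^{i\tau_v}F_v+O(h^\infty)$. By telescoping, it suffices to show that a product with $1-\sum_v\Op(\varphi_v)$ inserted at one of the $L$ times is negligible. Write the whole product, including the factors in $f_\alpha$ and $f'_\beta$, as an integral over chains of wave packets. There are $O(\log(1/h))$ factors. By \eqref{sparse} and Schur's test, the chains with a jump larger than $h^{1/4}$ contribute $O(h^\infty)$. So do those which pass far from the support of a cutoff.

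The remaining chains are bounded near both ends, and they satisfy \eqref{chain} with $\delta=C(\theta_0+h^{1/4})$. The insertion is at least $2pT$ steps from both ends. Iterating \eqref{chain}, we see that at that time they are within $C\theta_0+o(1)$ of $K$. There $\sum_v\varphi_v=1$, and \eqref{expand} follows.

Expand the right side of \eqref{expand}. Up to $O(h^\infty)$, only paths of $L$ edges from $o_{2p}$ to $o_{k-2p}$ contribute. We count their visits to each vertex, omitting the endpoint. Such a path is the middle part of a long word if and only if:
\begin{itemize}
\item it visits only vertices which occur in long words;
\item it visits each of $o_{2p},\dots,o_{k-2p-1}$ once;
\item for $2p<i\le k-2p$, it makes $B$ visits to vertices whose first half lies in $\cB_i$.
\end{itemize}
To see this, note that by Lemma \ref{code} the first condition forces the path, letter by letter, to be a concatenation in which the classes $c_{2p},\cB_{2p+1},c_{2p+1},\dots$ appear in order. The other two conditions fix the lengths of the runs.

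These conditions involve only the numbers of visits, which lie in $\{0,\dots,L\}$. Let $q$ be the number of vertices; it does not depend on $h$. Discrete Fourier inversion gives
\[
\cM_{\beta\alpha}=\sum_\tau c(\tau)\langle\Pi U_{\theta,\tau}^L\Pi f_\alpha,f'_\beta\rangle+O(h^\infty),\qquad|c(\tau)|\le1,
\]
where $\tau$ takes $(L+1)^q\approx1$ values. The matrices with columns $f_\alpha$ and $f_\beta'$ have norm $O(D^p)$.

Split each $\Pi U_{\theta,\tau}^L\Pi$ into its parts with singular values above and below $\sigma'=c\,\sigma(L+1)^{-q}D^{-2p}$, with $c$ small. The lower parts and the error contribute less than $\sigma$ in norm to $\cM$. So the ranks of the upper parts add up to at least $n$. For some $\tau$, the number of singular values $\ge\sigma'$ is therefore
\[
\gtrapprox D^{2p-1}\approx h^{-\frac{2p-1}{2p+1}\frac H\ell}.
\]
By \eqref{sizes}, \eqref{count} and $H\le\ell$,
\[
(\sigma')^2\gtrapprox h\,\Lambda^{-4p}D^{-2p}(D/\Lambda)^{k_0}\gtrapprox h^4e^{(H-\ell)L}.
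\]

Now choose $p$ with $\frac{2p-1}{2p+1}\frac H\ell>s$. Choose $k_0$ so large that $L\ge M_0\log(1/h)$ and $h^3e^{(H-\ell)L/2}\ge\rho^L$ for small $h$. Then take $\eta$ small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
We identify $\R^2$ with $\C$, and extend \eqref{action} linearly to complex polynomials whose coefficients may depend on $\theta$. The number of long words is bounded by a power of $1/h$. Hence the remainders in Proposition \ref{wkb} can be ignored.

The fourth moment is the sum of the terms
\begin{equation}\label{term}
\E\big[e^{i\Phi/h}\,b_{w^1}\overline{b_{w^2}}\,b_{w^3}\overline{b_{w^4}}\big],\qquad \Phi=S_{w^1}-S_{w^2}+S_{w^3}-S_{w^4},
\end{equation}
over certain quadruples. Say that a window has {\it type I} if $w^1=w^2$ and $w^3=w^4$ on it. Say that it has {\it type II} if $w^1=w^4$ and $w^2=w^3$ on it. The quadruples in the sum are those whose first window has type I and whose last window has type II.

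Suppose that the $i$-th window has neither type. Then on this window one of the four words differs from both its neighbours in the cyclic order. By symmetry we may assume that it is $w^1$. Write $z^j=z_{w^j,i}(\theta)$, and take
\[
P(z)=(z-z^2)(z-z^4)+(z^1-z^3)z .
\]
By \eqref{action} and a direct computation,
\[
-Y_{i,P}\Phi=P(z^1)-P(z^2)+P(z^3)-P(z^4)=2(z^1-z^2)(z^1-z^4)=:\Delta .
\]
The coefficients of $Y_{i,P}$ are bounded with all their derivatives. Lemma \ref{sep} gives $|\Delta|\gtrapprox\Lambda^{-2p}$ and $|\partial^\gamma\Delta|\lessapprox|\Delta|$. The operator $ih\Delta^{-1}Y_{i,P}$ fixes $e^{i\Phi/h}$. By \eqref{amp} and \eqref{sizes}, each integration by parts with it gains a factor $\lessapprox h\Lambda^{2p}\asymp h^{1/(2p+1)}$. For small $\eta$ the term \eqref{term} is thus $O(h^\infty)$.

For each remaining quadruple we can assign a type to every window, beginning with I and ending with II. These types and the pair $(w^1,w^3)$ determine $w^2$ and $w^4$. Two consecutive windows must receive different types. On their $2p-1$ common segments all four words agree. There are thus at most $2^kD^{2k-2p+1}$ such quadruples, and each contributes $\lessapprox\mathfrak b^4$.

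For the second moment, let $w\ne w'$. They differ on some window, say the $i$-th. The same argument with $P(z)=z$ gives $\E[\mathcal A_w\overline{\mathcal A_{w'}}]=O(h^\infty)$. Each of the $D^k$ diagonal terms is $\approx\mathfrak b^2$.
\end{proof}

\section{Proof of the main result (Theorem \ref{main})}
We begin with the statement announced in {\bf (a)}.

\begin{theorem}\label{dense}
Let $a\in\cU$, and let $\mu$ be an ergodic measure on $K$ with entropy $H>0$ and exponent $\ell$. Let $0<s<H/\ell$ and $0<r<e^{(H-\ell)/2}$, and let $\mathcal W$ be a neighbourhood of $0$ in $\mathcal E$. For every sufficiently small $h$ there is $b\in\mathcal W$ such that $\cN_{a+b}(h,r)\ge h^{-s}$.
\end{theorem}
\begin{proof}
We may assume that $a+\mathcal W\subset\cU$. Let $|\cdot|_*$ be given by Lemma \ref{realize}. The Schwartz seminorms of Hermite functions grow polynomially in their index. Hence there is $M>0$ such that, for small $h$, the symbol $q$ of any $Q=\Pi Q\Pi$ satisfies $|q|_*\le h^{-M}\|Q\|$. Put $\delta=h^{M+3}$.

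Choose $s<s'<H/\ell$ and $r<r'<\rho<e^{(H-\ell)/2}$. Then choose $M_0$ with $M_0\log(\rho/r')\ge M+14$. Apply Theorem \ref{sing} with $s',\rho,M_0$, taking $\theta_0$ so small that $|q_\theta|_*\le1$. For small $h$ we also have $|h\sum_v\tau_v\tilde\varphi_v|_*\le1$. By Lemma \ref{realize}, $U_{\theta,\tau}=U_{a'}$ for some $a'\in\cU$.

Since $L\ge M_0\log(1/h)$, we have $\rho^L\ge(r')^LN^5/\delta$. Proposition \ref{convert} gives $Q=\Pi Q\Pi$, $\|Q\|\le2\delta$, such that $U_{\theta,\tau}e^{iQ}$ has at least $ch^{-s'}/L-C$ resonances in $|\lambda|>r$. This exceeds $h^{-s}$ for small $h$, because $L=O(\log(1/h))$. The symbol of $hQ$ has $|\cdot|_*$-seminorm at most $1$. By Lemma \ref{realize} again, $U_{\theta,\tau}e^{iQ}=U_{a+b}$ with $b\in\mathcal W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For positive rationals $s,r$, let $\cU_{s,r}$ be the set of $a\in\cU$ which have an ergodic measure with $H/\ell>s$ and $e^{(H-\ell)/2}>r$. It is open, by the remarks after \eqref{chain}. For $j\ge1$, the set
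\[
\mathcal O_{s,r,j}=\{a\in\cU:\ \cN_a(h,r)\ge h^{-s}\text{ for some }h<1/j\}
\]
is open by Proposition \ref{upper}. By Theorem \ref{dense}, its closure contains $\cU_{s,r}$. Hence $\cU_{s,r}\setminus\mathcal O_{s,r,j}$ is nowhere dense. Let $\mathcal R$ be the complement in $\cU$ of these countably many sets.

Every $a\in\mathcal R$ satisfies \eqref{lawmu}, since $\cN_a(h,r)$ is monotone in $r$. Taking $\mu=\mu_*$, for which $H=\nu\ell$, gives the lower bound in \eqref{law}. The upper bound is Proposition \ref{upper}.
\end{proof}

\begin{corollary}\label{gap}
For $a\in\mathcal R$, the largest modulus $r_a(h)$ of a resonance satisfies
\[
\limsup_{h\to0}r_a(h)\ge e^{-\gamma_{\rm cl}/2}.
\]
\end{corollary}
\begin{proof}
The equilibrium state of $-\log J$ has $\ell-H=\gamma_{\rm cl}$. It is a Gibbs measure on a horseshoe, so its entropy is positive. Apply \eqref{lawmu} to it.
\end{proof}

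\end{document}
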